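\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ham}{\operatorname{Ham}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\dist}{\operatorname{dist}}

\title[Fixed points of iterates and quantum cohomology]{Degenerate symplectic fixed points of iterates and ramification of quantum cohomology}
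\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether the degenerate Arnol'd conjecture, now known to be false, is restored by analyticity or by iteration. For every $K$ we construct a real-analytic Hamiltonian diffeomorphism of a closed monotone K\"ahler manifold with exactly one periodic point of period at most $K$. In the other direction, consider a closed monotone manifold whose integral cohomology is generated in degree two. If its quantum cohomology is not semisimple in characteristic $p$, then an explicit $p$-power iterate of every Hamiltonian diffeomorphism has at least two fixed points, and we show that such a prime always exists. On monotone products of projective spaces with minimal Chern number one, the two results determine the primes exactly: arbitrarily high $p$-power iterates can have a single fixed point if and only if the quantum cohomology is semisimple in characteristic $p$.
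\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Arnol'd~\cite{Ar} conjectured that the number of fixed points of a Hamiltonian diffeomorphism $\varphi$ of a closed symplectic manifold $(M^{2n},\omega)$ is bounded below by the least number of critical points of a function on $M$, and hence by $n+1$. No nondegeneracy is assumed here. The bound $n+1$ holds for tori~\cite{CZ}, for aspherical manifolds~\cite{Fl} and for $\CP^n$~\cite{For}. In the presence of holomorphic spheres, Givental~\cite{Gi}, Schwarz~\cite{Sc} and Gong~\cite{Go} obtained weaker estimates from the quantum product. For a monotone toric or flag manifold, these estimates give the minimal Chern number $N$.

The conjecture was disproved in 2026. Counterexamples were found on the quadric threefold~\cite{OAI}, on $S^2\times S^2$~\cite{Ji} and on flag varieties~\cite{BK}. Jiao and Yuan~\cite{JY} then constructed maps with a single fixed point on many manifolds that carry a sphere of Chern number zero and small positive area. These results concern the first iterate of a smooth map. Two ways of rescuing a lower bound therefore remain: to require $\varphi$ to be real-analytic, and to count periodic points of bounded period. We show that neither gives more than one point in general. We also find an arithmetic condition on the Gromov--Witten invariants that forces a second periodic point.

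Throughout, monotone forms are scaled so that $[\omega]=c_1(TM)$ on $\pi_2(M)$. A Hamiltonian diffeomorphism is called \emph{real-analytic} if it is generated by a real-analytic Hamiltonian on $[0,1]\times M$.

\begin{thm}\label{thm:flex}
Let $M=\CP^{a_1-1}\times\dots\times\CP^{a_l-1}$, with all $a_i\ge2$ and with complex dimension $n\ge3$, carry the monotone product of Fubini--Study forms. Put $N=\gcd(a_1,\dots,a_l)$. For every $K\ge1$ there is a real-analytic $\varphi\in\ham(M,\omega)$ such that
\[
\#\Fix(\varphi^k)=N\qquad\text{for every $k\le K$ coprime to }a_1\cdots a_l .
\]
Each fixed point has finite multiplicity and corank at most two.
\end{thm}

By the estimates quoted above, $N$ is the least possible value. Taking $M=\CP^{a-1}\times\CP^{b-1}$ with primes $K<a<b$ gives the following.

\begin{cor}\label{cor:one}
For every $K$, some closed simply connected monotone K\"ahler manifold carries a real-analytic Hamiltonian diffeomorphism with exactly one periodic point of period at most $K$.
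\end{cor}

The coprimality condition in Theorem~\ref{thm:flex} reflects a real obstruction. Let $A_p$ be the small quantum cohomology algebra of a monotone manifold $M$ over $\F_p$, with the Novikov variable set equal to one. We call the prime $p$ \emph{ramified} if $A_p$ is not semisimple.

\begin{thm}\label{thm:rigid}
Let $(M^{2n},\omega)$ be a closed connected monotone symplectic manifold such that the ring $H^*(M;\F_p)$ is generated in degree two. If $p$ is ramified and $k=p^{(n+1)^2}$, then
\[
\#\Fix(\varphi^k)\ge2\qquad\text{for every }\varphi\in\ham(M,\omega).
\]
\end{thm}

Minkowski's discriminant theorem shows that ramified primes exist, which gives an unconditional statement.

\begin{cor}\label{cor:two}
Let $M$ be a closed connected monotone symplectic manifold of positive dimension such that $H^*(M;\Z)$ is generated in degree two, for example a monotone toric manifold. There is an integer $k$, depending only on $M$, such that $\#\Fix(\varphi^k)\ge2$ for all $\varphi\in\ham(M,\omega)$. In particular, every Hamiltonian diffeomorphism of $M$ has at least two periodic points.
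\end{cor}

By Corollary~\ref{cor:one}, no such $k$ works for all of these manifolds at once. Together, the two theorems recover the ramified primes from the dynamics.

\begin{cor}\label{cor:iff}
Let $M$ be a monotone product of projective spaces with $N=1$, and let $p$ be a prime. The following are equivalent.
\begin{itemize}
\item[(i)] The algebra $A_p$ is semisimple.
\item[(ii)] For every $r$ there is a real-analytic $\varphi\in\ham(M,\omega)$ with $\#\Fix(\varphi^{p^r})=1$.
\item[(iii)] For $r=(n+1)^2$ there is a smooth $\varphi\in\ham(M,\omega)$ with $\#\Fix(\varphi^{p^r})=1$.
\end{itemize}
\end{cor}

The proof of Theorem~\ref{thm:flex} joins fixed points by an invariant arc and then collapses the arc. This scheme goes back to Takens~\cite{Ta} for functions. It was used by Buhovsky, Humili\`ere and Seyfaddini~\cite{BHS} for Hamiltonian homeomorphisms, and by Jiao and Yuan~\cite{JY} for smooth maps. Indeed, the smooth case of Theorem~\ref{thm:flex} with $K=1$ can also be obtained by applying \cite[Proposition~2.8]{JY} to the rotation in Section~\ref{sec:flex}. Our construction has two new features. The arc is created by perturbations whose supports do not return to themselves within $K$ iterations, so that no short periodic orbit appears. It is then collapsed to a polynomial singularity, which survives analytic approximation.

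The use of quantum Steenrod operations in Hamiltonian dynamics is due to Shelukhin~\cite{Sh2} and \c{C}ineli--Ginzburg--G\"urel~\cite{CGG}; see also \cite{SW,BSWX}. For Theorem~\ref{thm:rigid} we apply the operations of Seidel and Wilkins~\cite{SW} to a nilpotent element of $A_p$. We show that this element forces the range of degrees in local Floer homology to grow with each $p$-fold iteration.

We do not obtain more than two periodic points, and Theorem~\ref{thm:rigid} makes essential use of the hypothesis on the cohomology ring. The following statement is left open. By Corollary~\ref{cor:one}, it cannot hold with a universal bound on the periods.

\begin{conj}
Every Hamiltonian diffeomorphism of a closed symplectic manifold of dimension $2n$ has at least $n+1$ periodic points.
\end{conj}

\subsection{Examples}
On $\CP^1\times\CP^2$ the ramified primes are $2$ and $3$. For each $k$ coprime to $6$, the $k$th power of some real-analytic Hamiltonian diffeomorphism has a single fixed point. This is impossible for $k=2^{16}$ and for $k=3^{16}$.

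For the monotone blow-up of $\CP^2$ at one point, Batyrev's presentation gives $A_p=\F_p[x]/(x^4+x^3-1)$. The discriminant of this polynomial is $-283$. Hence every Hamiltonian diffeomorphism has two periodic points whose periods divide $283^9$.

\subsection{Organization of the paper}
Section~\ref{sec:pre} fixes conventions and states the results from Floer theory that we use. Section~\ref{sec:merge} proves the merging result, and Section~\ref{sec:flex} deduces Theorem~\ref{thm:flex}. These two sections use no Floer theory. Section~\ref{sec:rigid} proves Theorem~\ref{thm:rigid} and Corollaries~\ref{cor:two} and~\ref{cor:iff}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations and conventions}
The manifold $M$ is closed, connected and monotone. We put $\Per_K(\varphi)=\bigcup_{k\le K}\Fix(\varphi^k)$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$, the flow of $H$ is $\varphi_H^t$, and $H^{(k)}$ is the $k$th iterate of $H$. Each Hamiltonian diffeomorphism comes with a generating Hamiltonian, and compositions are generated by concatenation.

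The action of a capped orbit is $\int_0^1H\,dt$ minus the area of the capping. Let $\rho:\Sp(2n)\to S^1$ be the Salamon--Zehnder map~\cite{SZe}. The mean index is $\pm1/\pi$ times the variation of $\arg\rho$ along the linearized flow. The sign is chosen so that a nondegenerate maximum of a $C^2$-small Hamiltonian has positive mean index. Recapping by a sphere of area $a$ lowers the action by $a$ and the mean index by $2a$.

We call two fixed points \emph{equivalent} if they have cappings with the same action and the same mean index. This property is unaffected by composition with a flow whose Hamiltonian vanishes near both points.

\begin{lem}\label{lem:action}
Let $M$ be simply connected, and let $c$ be a path joining two equivalent fixed points $P,P'$ of $\varphi$. There is a homotopy from $c$ to $\varphi\circ c$, with fixed endpoints, of symplectic area zero. In a trivialization of $TM$ over any such homotopy, the variation of $\arg\rho(d\varphi)$ along $c$ is zero.
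\end{lem}

\begin{proof}
Fix a capping of $P$. Gluing to it the strip swept out by $c$ under the isotopy, and a homotopy $D$ from $c$ to $\varphi\circ c$, gives a capping of $P'$. Up to homotopy, every capping of $P'$ arises in this way.

By Stokes' theorem, the two actions differ by $\pm\int_D\omega$. The linearized flow along $c$ shows that the two mean indices differ by $\pm1/\pi$ times the variation in the statement. By equivalence and monotonicity, $P'$ has a capping with the same action as that of $P$, and every such capping has the same mean index.
\end{proof}

\subsection{Filtered Floer homology}
In the rest of this section, $H^*(M;\F_p)$ is concentrated in even degrees. Put $QH=H^*(M;\F_p)\otimes\F_p[q,q^{-1}]$ with $\deg q=2$, where a sphere of area $a$ is weighted by $q^a$. Its degree-zero part is $A_p$. Floer groups are taken over the same ring and graded so that the PSS map preserves degrees. Multiplication by $q$ lowers the action by one.

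Call $H$ \emph{one-pointed} if $\varphi_H^1$ has exactly one fixed point and this point has a capping of action zero. The action spectrum then consists of integers. The Floer homology
\[
F(H)=HF^{<1/2}(H)
\]
is a finitely generated graded $\F_p[q]$-module with $F(H)[q^{-1}]=QH$. We write $L(H)$ for its image in $QH$. Its torsion submodule is a sum of modules $\F_p[q]/(q^b)$. These are the \emph{finite bars}, and $b$ is the length of the bar.

Let $V(H)$ be the local Floer homology of the fixed point. It is the homology in the action window $(-\frac12,\frac12)$, so there is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to F(H)\xrightarrow{\ q\ }F(H)\to V(H)\to\cdots .
\end{equation}
We use the following facts about a one-pointed $H$.
\begin{itemize}
\item[(F1)] The degrees in which $V(H)$ is nonzero lie in an interval of length $2n$ \cite[Section~3]{GG2}.
\item[(F2)] For $h\in H^2(M;\F_p)$ we have $h*L(H)\subset qL(H)$. This is the strict Lusternik--Schnirelmann inequality for isolated orbits \cite[Proposition~6.2]{GG1}, combined with the integrality of the spectrum; compare \cite[Theorem~3.1]{Go}.
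\item[(F3)] If $H^{(p)}$ is also one-pointed, the total length of its finite bars is at least $p$ times that of $H$ \cite[Theorem~D]{Sh1}.
\item[(F4)] If moreover no eigenvalue of $d\varphi_H^1$ at the fixed point is a nontrivial $p$th root of unity, then $\dim V(H^{(p)})=\dim V(H)$ \cite[Theorem~1.1]{GG2}.
\end{itemize}

\subsection{Quantum Steenrod operations}
Write $H^*(B\Z/p;\F_p)=\F_p[u]\langle\theta\rangle$ with $\deg u=2$ and $\deg\theta=1$. By monotonicity, all the counts below are finite sums, so we may use polynomials in $u$.

To a homogeneous $\alpha\in QH$, Seidel and Wilkins \cite[Section~1c]{SW} attach an operation $Q\Sigma_\alpha$, which we denote by $\Psi_\alpha$. It is an $\F_p[q^{\pm1},u]$-linear endomorphism of $QH[u]$ of degree $p\deg\alpha$, and
\begin{equation}\label{eq:SW}
\Psi_\alpha\Psi_\beta=\Psi_{\alpha*\beta},\qquad
\Psi_{q\alpha}=q^p\Psi_\alpha,\qquad
\Psi_\alpha(\gamma)\equiv\alpha^{*p}*\gamma\pmod u .
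\end{equation}
The quantum Steenrod power is $\St(\alpha)=\Psi_\alpha(1)$. Its term of lowest order in $q$ is a classical total Steenrod power, so $\St(\alpha)\ne0$ when $\alpha\neq0$.

Suppose that $H$ and $H^{(p)}$ are one-pointed. We need two properties of the equivariant Floer homology $F_{\rm eq}=HF^{<1/2}_{\Z/p}(H^{(p)})$.
\begin{itemize}
\item[(E1)] The filtration by the degree in $u$ and $\theta$ gives a spectral sequence converging to $F_{\rm eq}$, with first page $F(H^{(p)})\otimes\F_p[u]\langle\theta\rangle$. The equivariant PSS map identifies $F_{\rm eq}[q^{-1}]$ with $QH[u]\langle\theta\rangle$, and it induces the ordinary PSS isomorphism on the first page. We write $\cL\subset QH[u]$ for the image of the even part of $F_{\rm eq}$.
\item[(E2)] Put $\Bbbk=\F_p((u))$. Then $\cL$ and the classes $\St(\beta)$, for homogeneous $\beta\in L(H)$, span the same $\Bbbk[[q]]$-submodule of $H^*(M;\F_p)\otimes\Bbbk((q))$.
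\end{itemize}
Property (E2) combines two known results. First, the map $\beta\mapsto\beta^{\otimes p}$, followed by the equivariant pants product, induces an isomorphism onto the filtered Tate Floer homology of $H^{(p)}$ after Frobenius base change to $\Bbbk[[q]]$; see \cite{Se,SZ} and \cite[Sections~6--7]{Sh1}. Second, the PSS maps identify this composition with $\St$. For this and for the equivariant PSS map, see \cite{CGG,Sh2} when $p=2$ and \cite{BX,BSWX} for all $p$. As usual, the groups of a degenerate Hamiltonian are defined by a small perturbation, which is harmless because $1/2$ is not in the spectrum.

\section{Merging fixed points without creating periodic points}\label{sec:merge}

In this section $M$ is simply connected and $2n\ge6$.

\subsection{The model}
Use coordinates $(x,y,w)$ on $\R^2\times\R^{2n-2}$, with $w=(w',w'')$ and symplectic form $dy\wedge dx+dw''\wedge dw'$. Fix $m\ge1$ and put
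\[
r_j=j-\frac m2,\quad v(x)=\prod_{j=0}^m(x-r_j),\quad f_0=y\,v(x),\quad Q=(\log2)\langle w',w''\rangle .
\]
Let $R$ be either the identity or the map that changes the signs of the first coordinates of $w'$ and $w''$. The model map
\[
\Phi=R\circ\varphi^1_{f_0+Q}
\]
is defined near the segment $I=[r_0,r_m]$ of the $x$-axis. It acts on $w$ by a hyperbolic linear map $B$. On $I$ it fixes the points $r_j$ and moves the intervals between them monotonically. The merged germ will be
\begin{equation}\label{eq:germ}
G=R\circ\varphi^1_{f+Q},\qquad f(x,y)=y\prod_{j=0}^m(x-r_jy).
\end{equation}

\begin{prop}\label{prop:merge}
Let $P_0,\dots,P_m$ be distinct equivalent fixed points of $\varphi\in\ham(M,\omega)$. Suppose that the germ of $\varphi$ at $P_j$ is symplectically conjugate to the germ of $\Phi$ at $r_j$, and that $\Per_{K+m}(\varphi)$ is finite. Put $\Omega=\Per_K(\varphi)\setminus\{P_0,\dots,P_m\}$. By composing $\varphi$ with flows of Hamiltonians that vanish near $\Omega$, one obtains a map $\varphi'$ with
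\[
\Per_K(\varphi')=\Omega\sqcup\{P\},
\]
where $P$ is a fixed point at which the germ of $\varphi'$ is conjugate to $G$.
\end{prop}

\subsection{Perturbations that do not return}
Call a set $S$ \emph{$K$-free} for $\varphi$ if $\varphi^i(S)\cap S=\emptyset$ for $1\le i\le K$. A compact $K$-free set has a $K$-free neighborhood.

\begin{lem}\label{lem:free}
If $\psi$ is compactly supported in an open $K$-free set $S$, then $\Per_K(\psi\varphi)=\Per_K(\varphi)$.
\end{lem}

\begin{proof}
For $z\in S$ and $1\le i\le K$ we have $(\psi\varphi)^i(z)=\varphi^i(z)\notin S$. So no orbit of period at most $K$ of either map meets $S$. The two maps have the same orbits avoiding $S$.
\end{proof}

We obtain $K$-free sets by general position. Suppose that $\Per_K(\varphi)$ is finite. Let $h$ map a compact manifold $X$ of dimension at most two into $M$, and let $X_0\subset X$ be a closed set with $h(X_0)$ $K$-free. Then a small perturbation of $h$ relative to $X_0$ makes $h(X)$ $K$-free. To see this, first push $h$ off $\Per_K(\varphi)$. Next, subdivide $X$ so finely that $h(X')\cap\varphi^ih(X'')=\emptyset$ whenever the cells $X',X''$ touch. For disjoint cells apply transversality, using $2+2<2n$. The perturbation can also be made to avoid finitely many given arcs away from $X_0$.

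The next lemma is a variant of results in \cite{BHS} and \cite[Lemma~2.7]{JY}. The area correction in its proof comes from there.

\begin{lem}\label{lem:transport}
{\rm(a)} Let $\gamma_s:[0,1]\to M$, $s\in[0,1]$, be an isotopy of embedded arcs that is stationary near the endpoints and sweeps out total area zero. Let $U$ be an open set containing every $\gamma_s((0,1))$. Then $\psi\circ\gamma_0=\gamma_1$ for the time-one map $\psi$ of some Hamiltonian compactly supported in $U$.

{\rm(b)} Let $E$ be a symplectic germ along the segment $[0,1]$ of the $t$-axis, in Darboux coordinates $(t,\tau,w)$. Suppose that $E$ fixes the segment pointwise and is the identity near its ends, and that the loop $t\mapsto dE(t,0,0)$ is contractible in $\Sp(2n)$. Then $E$ is the germ of the time-one map of a Hamiltonian supported arbitrarily close to the subarc along which $E$ differs from the identity.
\end{lem}

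\begin{proof}
(a) We may assume that the isotopy is stationary near $s=0,1$. The area $a(s)$ swept out up to time $s$ then vanishes near $s=0,1$. Choose a thin Darboux tube in $U$ around a stationary subarc, in which that subarc is the $t$-axis. In one symplectic plane of the $w$-variables, displace the subarc by
\[
\bigl(\kappa(s)\,g_1(t),\ b(s)\,g_2(t)\bigr).
\]
Here $\kappa=1$ on the support of $a$ and $\kappa(0)=\kappa(1)=0$. The functions $g_1,g_2$ are compactly supported and $C^0$-small, with $\int g_1g_2'\,dt$ large. The swept area changes by $\pm\kappa b\int g_1g_2'\,dt$, so a suitable small multiple $b$ of $a$ makes it vanish for all $s$.

Now $\omega(\partial_s\gamma,\partial_t\gamma)\,dt$ has a compactly supported primitive for each $s$. Extend the negative of this primitive to a function $H_s$, compactly supported in $U$, with $X_{H_s}=\partial_s\gamma$ along the arc.

(b) Let $\delta_s(t,\tau,w)=(t,s^2\tau,sw)$. Along the axis $dE$ fixes $\partial_t$, and hence preserves $d\tau$. The symplectic germs $\delta_s^{-1}E\delta_s$ therefore extend smoothly to $s=0$, with limit
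\[
(t,\tau,w)\mapsto(t,\tau+Q_t(w),A(t)w).
\]
Here $A$ is a loop in $\Sp(2n-2)$, and $Q_t$ is the unique quadratic form that makes this map symplectic. The loop $A$ is contractible, because $\pi_1\Sp(2n-2)\to\pi_1\Sp(2n)$ is an isomorphism.

Contracting $A$ completes a path from $E$ to the identity through germs that fix the axis and are trivial near its ends. The generating Hamiltonians have zero differential along the axis. We normalize them to vanish on the axis. They then vanish near the ends and can be cut off.
\end{proof}

\subsection{Connecting two fixed points}
A \emph{model along $[r_0,r_j]$} for $\varphi$ is a symplectic embedding $\iota$ of a neighborhood of this segment such that $\iota\Phi=\varphi\iota$ near the segment and $\iota(r_i)=P_i$ for $i\le j$. Under the hypotheses of Proposition~\ref{prop:merge}, a model exists for $j=0$.

\begin{lem}\label{lem:connect}
Let $P_0,\dots,P_m$ be as in Proposition~\ref{prop:merge}, and let $j<m$. Suppose that $\varphi$ has a model along $[r_0,r_j]$ and that $\Per_{K+1}(\varphi)$ is finite. By composing $\varphi$ with flows of Hamiltonians that vanish near $\Per_{K+1}(\varphi)$, one obtains a map $\varphi'$ that has a model along $[r_0,r_{j+1}]$ and satisfies $\Per_K(\varphi')=\Per_K(\varphi)$.
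\end{lem}

\begin{proof}
Over the interval $(r_j,r_{j+1})$, let $t$ be the time coordinate of the vector field $v\,\partial_x$, and put $\tau=yv(x)$. Then
\[
\Phi(t,\tau,w)=(t+1,\tau,Bw).
\]
We write $t$ for the point $(t,0,0)$, and $t=\pm\infty$ for the two ends of the interval.

The given model and the conjugacy at $P_{j+1}$ provide conjugacies $\iota_\pm$ near $t=\pm\infty$. Extend them along the whole $t$-axis by the rule $\iota_\pm\Phi=\varphi\iota_\pm$. Let $Z_0$ be the union of $\Per_{K+1}(\varphi)$ and the arc $\iota([r_0,r_j])$. This set is $\varphi$-invariant.

We are free to choose the origin of $t$, and to compose the conjugacy at $P_{j+1}$ with a power of $\varphi$. We may thus assume that
\[
\Gamma_-=\iota_-([-\infty,K+2]),\qquad\Gamma_+=\iota_+([-K-2,\infty])
\]
are disjoint short embedded arcs, which meet $Z_0$ only at $\iota_\pm(\pm\infty)$.

\smallskip
\noindent\textbf{Step 1: connecting one orbit.}
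Fix a nonzero vector $e\in\R^{2n-2}$. By general position there is a $(K+1)$-free embedded arc from $\iota_-(0)$ to $\iota_+(0)$ that meets $\Gamma_-\cup\Gamma_+\cup Z_0$ only at its endpoints. We choose it to leave and arrive along the $e$-direction of the two charts.

By the isotropic neighborhood theorem, this arc has a Darboux chart $\chi$ in which it is the segment $\{0\}\times\{0\}\times[0,e]$, such that
\[
\chi=\iota_-\ \text{ near }(0,0,0),\qquad
\chi(t,\tau,w)=\iota_+(t,\tau,w-e)\ \text{ near }(0,0,e).
\]
Let $S$ be a thin open box around the segment, contained in $\{|t|<\frac14\}$. It is $(K+1)$-free and disjoint from $Z_0$. It meets $\Gamma_-$ only along the line $\chi(t,0,0)$, and $\Gamma_+$ only along the line $\chi(t,0,e)$.

Let $\lambda(w)$ be the linear function with Hamiltonian vector field $e$. Let $\psi_1$ be the time-one map of $\kappa_1(t)\kappa_2(\tau,w)\lambda(w)$. The cutoffs are chosen so that this function is supported in $S$, with $0\le\kappa_1\le1$, $\kappa_1=1$ near $0$, and $\kappa_2=1$ near $\{0\}\times[0,e]$. Since $\lambda(e)=0$,
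\begin{equation}\label{eq:shift}
\psi_1\chi(t,0,0)=\chi(t,0,\kappa_1(t)e),
\qquad\text{and}\qquad
\psi_1\iota_-=\iota_+\ \text{ near }t=0 .
\end{equation}
Put $\varphi_1=\psi_1\varphi$. By Lemma~\ref{lem:free}, $\Per_{K+1}(\varphi_1)=\Per_{K+1}(\varphi)$.

The relation $\iota_+\Phi=\varphi_1\iota_+$ holds for $t\ge-\frac12$. Let $\iota_0$ be the germ along the axis that equals $\iota_-$ for $t\le-\frac12$ and satisfies $\iota_0\Phi=\varphi_1\iota_0$. Both $\iota_0$ and $\iota_+$ are injective on the axis, and $\iota_0$ maps it into the complement of $Z_0$. Since $S$ is $(K+1)$-free,
\[
\iota_0(t+i)=\varphi^i\psi_1\iota_-(t)\qquad\text{for }|t|\le\tfrac12,\ 0\le i\le K+1 .
\]
We claim that
\begin{equation}\label{eq:inj}
\iota_0(t)=\iota_+(t'),\quad t\le K+1,\quad t'\ge0\qquad\Longrightarrow\qquad t=t' .
\end{equation}
The case $t\le-\frac12$ does not occur, because $\Gamma_-\cap\Gamma_+=\emptyset$. Otherwise, choose $0\le i\le K+1$ with $|t-i|\le\frac12$ and apply $\varphi^{-i}$. This gives $\psi_1\iota_-(t-i)=\iota_+(t'-i)$. The left side lies in $S\cup\Gamma_-$ and the right side lies in $\Gamma_+$, so this point lies in $S$. Comparing $t$-coordinates in \eqref{eq:shift} proves the claim.

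\smallskip
\noindent\textbf{Step 2: connecting the rest of a fundamental domain.}
The germs $\iota_0$ and $\iota_+$ agree near $[0,\eta]\cup[1-\eta,1]$ for some small $\eta>0$. Let $\alpha$ and $\beta$ be their respective restrictions to the arc $[\eta,1-\eta]$. Define
\[
c(t)=\iota_0(t)\ \ (t\le0),\qquad c(t)=\iota_+(t)\ \ (t\ge0),
\]
and put $Z=Z_0\cup c\bigl([-\infty,\eta]\cup[1-\eta,\infty]\bigr)$. By \eqref{eq:inj}, the following hold:
\begin{itemize}
\item $c$ is an embedded arc joining $P_j$ and $P_{j+1}$;
\item the interiors of $\alpha$ and $\beta$ avoid $Z$;
\item $\alpha\cup\beta$ is $K$-free for $\varphi_1$.
\end{itemize}

Up to parametrization, $\varphi_1\circ c$ is the path $c$ with $\beta$ replaced by $\alpha$. By Lemma~\ref{lem:action}, there is therefore a homotopy from $\alpha$ to $\beta$ of area zero, which we take stationary near the endpoints. By general position, we may assume that it is an isotopy of embedded arcs whose interiors avoid $Z$, and that its image is $K$-free for $\varphi_1$.

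Let $U$ be a $K$-free neighborhood of this image, with $Z$ removed. Lemma~\ref{lem:transport}(a) gives $\psi_2$, supported in $U$, with $\psi_2\circ\alpha=\beta$. The germ
\[
E=\iota_+^{-1}\psi_2\iota_0
\]
fixes $[0,1]$ pointwise and is the identity near $[0,\eta]\cup[1-\eta,1]$.

The map $\psi_2\varphi_1$ sends $c$ to a reparametrization of itself, and the homotopy given by this reparametrization has area zero. Frame $TM$ along $c$ by $\iota_0$, $\iota_+$ and the coordinates $(x,y,w)$. In this frame the derivative of $\psi_2\varphi_1$ is $d\Phi$, multiplied by the loop $dE$ over $-1\le t\le0$. Along $I$ we have $d\Phi=\operatorname{diag}(a,a^{-1})\oplus B$ with $a>0$, so $\rho(d\Phi)$ is constant. Lemma~\ref{lem:action} now shows that the loop $dE$ is contractible.

By Lemma~\ref{lem:transport}(b), we can compose $\psi_2$ with a further Hamiltonian diffeomorphism supported in $U$ to obtain $\psi$ with $\psi\iota_0=\iota_+$ near $[0,1]$. Put $\varphi'=\psi\varphi_1$. Since $\psi$ is the identity near $Z$, the germ equal to $\iota_0$ for $t\le0$ and to $\iota_+$ for $t\ge0$ conjugates $\Phi$ to $\varphi'$. It extends the given model. Finally, $\Per_K(\varphi')=\Per_K(\varphi)$ by Lemma~\ref{lem:free}.
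\end{proof}

\subsection{Collapsing the arc}

\begin{lem}\label{lem:planar}
For all $\eta,\varepsilon>0$ there is a smooth function $f_1$ on $\R^2$ with the following properties. The difference $f_1-f_0$ is supported in $\{|x|\le\frac m2+2\eta,\ |y|\le\varepsilon\}$ and is bounded by $C\varepsilon$, with $C$ independent of $\varepsilon$. The origin is the only critical point of $f_1$, and $f_1=f$ near it.
\end{lem}

\begin{proof}
The roots $r_j$ are symmetric about zero, so $W(x,b)=\prod_j(x-r_j\sqrt b)$ is a polynomial in $x$ and $b$. Given $\vartheta>0$, choose a smooth even function $b(y)$ such that
\[
b=y^2\ \text{ near }0,\qquad b=1\ \text{ for }|y|\ge\varepsilon,\qquad 0\le yb'(y)\le\vartheta .
\]
This is possible because $\int_0dy/y$ diverges. Put $f_*=yW(x,b(y))$. It equals $f$ for small $|y|$ and equals $f_0$ for $|y|\ge\varepsilon$.

For $y\ne0$ we have $f_*=y\,b^{(m+1)/2}\,v(x/\sqrt b)$. At a zero of $\partial_xf_*$ we have $v'(x/\sqrt b)=0$, and so $v(x/\sqrt b)\ne0$. At such a point
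\[
\partial_yf_*=\bigl(y\,b^{(m+1)/2}\bigr)'\,v(x/\sqrt b)\ne0 .
\]
On the line $y=0$ we have $\partial_yf_*=x^{m+1}$. Hence the origin is the only critical point of $f_*$.

On the strips $\frac m2+\eta\le|x|\le\frac m2+2\eta$, the function $W$ has the sign of $v(x)$ and $|W|\ge\eta^{m+1}$. For small $\vartheta$, the derivative $\partial_yf_*=W+yb'\,\partial_bW$ has the same sign there. So does $\partial_yf_0=v$. We may therefore take $f_1=f_0+\kappa(x)(f_*-f_0)$, where the cutoff $\kappa$ passes from $1$ to $0$ in these strips.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:merge}]
Applying Lemma~\ref{lem:connect} $m$ times, we may assume that $\varphi$ has a model $\iota$ along $I$. Let $\mathcal N$ be a neighborhood of $I$ on which $\iota$ is a conjugacy and whose image avoids $\Omega$. Put $F_0=f_0+Q$. Choose $\eta$ so small that the box
\[
\mathcal B=\{|x|\le\tfrac m2+2\eta,\ |y|\le\eta,\ |w|\le\eta\}
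\]
remains in $\mathcal N$ under the flow of $F_0$ for times $|t|\le K+1$.

Let $\kappa(w)$ be a radial cutoff supported in $\{|w|\le\eta\}$ and equal to one near $0$. With $f_1$ from Lemma~\ref{lem:planar} and $\varepsilon<\eta$, put
\[
F_1=F_0+\kappa(w)(f_1-f_0),\qquad\Phi'=R\circ\varphi^1_{F_1}.
\]
The map $\Phi^{-1}\Phi'$ is generated by $(F_1-F_0)\circ\varphi_{F_0}^t$, which is compactly supported in $\mathcal N$. Define $\varphi'=\varphi\circ\iota\Phi^{-1}\Phi'\iota^{-1}$.

Outside $\mathcal B$ the flows of $F_0$ and $F_1$ agree. So an orbit of $\varphi'$ of period at most $K$ either lies in $\Omega$, or stays in $\iota(\mathcal N)$ and is an orbit of $\Phi'$. It remains to find the latter orbits.

Along the flow of $F_1$,
\[
\frac d{dt}\bigl(|w'|^2-|w''|^2\bigr)\ge\bigl(2\log2-C_\kappa\sup|f_1-f_0|\bigr)|w|^2 ,
\]
where $C_\kappa$ depends only on $\kappa$. For small $\varepsilon$ the right side is positive when $w\ne0$. Since $R$ preserves $|w'|^2-|w''|^2$, every periodic point of $\Phi'$ lies in the invariant plane $w=0$.

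On that plane, $\Phi'$ is the time-one map of $f_1$. The polynomial $f$ is a product of $m+2$ distinct real linear forms, so the only zero of $X_{f_1}$ has index $-(m+1)$. A closed orbit would enclose zeros of total index one. Hence the origin is the only periodic point, and $\Phi'=G$ near it.
\end{proof}

\section{Proof of Theorem~\ref{thm:flex}}\label{sec:flex}

Let $\cK$ be the set of integers $1\le k\le K$ coprime to $a_1\cdots a_l$. We need two more lemmas. The first adapts \cite[Lemma~2.3]{JY} to iterates.

\begin{lem}\label{lem:linear}
Suppose that $\varphi$ equals a linear map $T_0$ in a Darboux chart at a fixed point $P$. Let $T_s$, $s\in[0,1]$, be a path in $\Sp(2n)$ with $\det(T_s^k-\mathrm{Id})\ne0$ for all $k\in\cK$. By a modification supported arbitrarily near $P$, we can make $\varphi$ equal to $T_1$ near $P$ without changing $\Fix(\varphi^k)$ for $k\in\cK$. The action of $P$ is unchanged. If $\rho(T_s)$ is constant, so is its mean index.
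\end{lem}

\begin{proof}
By subdividing the path, it suffices to treat the case $T_1=\varphi_{Q'}^1T_0$, where $Q'$ is a quadratic form as small as we please. Let $\psi$ be the time-one map of $\kappa(z/r)Q'(z)$, where $\kappa$ is a fixed cutoff.

The Lipschitz constant of $(\psi T_0)^k-T_0^k$ is $O(\|Q'\|)$, uniformly in $r$. Hence $0$ is the only fixed point of $(\psi T_0)^k$ in $\R^{2n}$ for $k\in\cK$. For small $r$, every orbit of period at most $K$ that meets the support of $\psi$ stays in the chart. So $\psi\varphi$ has the required fixed points. The Hamiltonian vanishes at $P$, and the linearized flow is extended by the path $T_s$.
\end{proof}

\begin{lem}\label{lem:analytic}
Let $\varphi\in\ham(M,\omega)$, and let $\mathcal P$ be a finite set of fixed points. Suppose that for some $c>0$ and some integer $d\ge1$,
\begin{equation}\label{eq:loj}
\dist(\varphi^k(z),z)\ge c\,\dist(z,\mathcal P)^d\qquad(z\in M,\ k\in\cK).
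\end{equation}
Then there is a real-analytic $\varphi'\in\ham(M,\omega)$ with the same $d$-jets as $\varphi$ on $\mathcal P$, such that $\Fix(\varphi'^k)=\mathcal P$ for $k\in\cK$.
\end{lem}

\begin{proof}
The $d$-jets of symplectic germs at the points of $\mathcal P$ form a finite-dimensional manifold. Its tangent space at the identity consists of the jets of Hamiltonian vector fields. Choose real-analytic functions $G_i$ whose vector fields span this tangent space. The map that sends $s=(s_i)$ to the jets of $\varphi^1_{\sum s_iG_i}$ is then a submersion at $0$.

Approximate the Hamiltonian of $\varphi$ in the $C^\infty$ topology by a real-analytic one, with time-one map $\varphi''$. For a suitable small $s$, the real-analytic map $\varphi'=\varphi''\circ\varphi^1_{\sum s_iG_i}$ has the same $d$-jets as $\varphi$ on $\mathcal P$. It can be taken arbitrarily $C^{d+1}$-close to $\varphi$.

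By Taylor's theorem, $\dist(\varphi'^k(z),\varphi^k(z))\le\frac c2\dist(z,\mathcal P)^d$ for all $z\in M$ and $k\in\cK$. Now apply \eqref{eq:loj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
\textbf{Step 1: a rotation of finite order.}
A line in the factor $\CP^{a-1}$ has area $a$. The Hamiltonian $\sum_{j=0}^{a-1}j|z_j|^2/|z|^2$ therefore generates $\operatorname{diag}(1,\zeta,\dots,\zeta^{a-1})$, where $\zeta$ is a primitive $a$th root of unity. With its constant capping, the $j$th coordinate point has action $j$ and mean index
\[
\frac2a\sum_i(j-i)=2j-(a-1).
\]
The complex eigenvalues at this point are the nontrivial $a$th roots of unity, each occurring once.

Let $\sigma$ be the product of these maps. For $k\in\cK$, the fixed points of $\sigma^k$ are the $a_1\cdots a_l$ coordinate points. The point $(j_1,\dots,j_l)$ has action $J=\sum j_i$ and mean index $2J-n$. The areas of spheres form the group $N\Z$. Hence points with the same residue of $J$ modulo $N$ are equivalent, and we group the fixed points into these $N$ nonempty classes.

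\smallskip
\noindent\textbf{Step 2: hyperbolic germs.}
Near each fixed point, $\sigma$ is unitary in a suitable Darboux chart. Its complex eigenvalues are invariant under conjugation. It is therefore conjugate to the cotangent lift $\operatorname{diag}(g,g^{-T})$ of some $g\in O(n)$, and $\det g$ is the same at all fixed points.

Deform $g$ along the ray $tg$, $t\ge1$, and then through expanding matrices to
\[
\operatorname{diag}(e^\mu,\,2\det g,\,2,\dots,2),
\]
where $\mu>0$ is arbitrary. The second deformation exists because any compact path in $GL(n,\R)$ becomes expanding after multiplication by a large constant. The cotangent lifts of these matrices satisfy the hypothesis of Lemma~\ref{lem:linear}. On cotangent lifts $\rho$ takes the values $\pm1$, so it is constant along the path. Thus the modification preserves equivalence.

Consider a class with $m+1\ge2$ points $P_0,\dots,P_m$. The vector field $v\,\partial_x$ is smoothly linearizable at $r_j$, and the flow of $f_0$ is its cotangent lift. If we take $\mu=|v'(r_j)|$ at $P_j$ and choose $R$ according to $\det g$, the new germ at $P_j$ is conjugate to the germ of $\Phi$ at $r_j$.

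The fixed points are now hyperbolic. By the usual transversality argument \cite{Ro}, a $C^\infty$-small Hamiltonian perturbation supported away from them makes $\Per_{K+a_1\cdots a_l}$ finite. This does not change the fixed points of the $k$th iterate for $k\in\cK$.

\smallskip
\noindent\textbf{Step 3: merging.}
Apply Proposition~\ref{prop:merge} to each class with at least two points in turn. Each application lowers the bound on the controlled periods by $m$, so that bound stays at least $K$. We obtain a smooth map $\varphi$ and a set $\mathcal P$ of $N$ points with $\Fix(\varphi^k)=\mathcal P$ for $k\in\cK$. At each point of $\mathcal P$, the germ of $\varphi$ is either hyperbolic or of the form \eqref{eq:germ}.

\smallskip
\noindent\textbf{Step 4: analytic approximation.}
In the second case, put $z=(x,y)$. Then
\[
G^k(z,w)-(z,w)=\bigl(kX_f(z)+O(|z|^{m+2}),\ (B^k-\mathrm{Id})w\bigr).
\]
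The two components of $X_f$ are homogeneous of degree $m+1$. They have no common complex factor, because $f$ has distinct linear factors. So \eqref{eq:loj} holds with $d=a_1\cdots a_l$, and Lemma~\ref{lem:analytic} gives the required real-analytic map.

The $(m+1)$-jet at each merged point is unchanged by this approximation. Eliminating $w$ from the fixed point equation shows that the point has corank two and multiplicity $(m+1)^2$.
\end{proof}

\section{Ramified primes and periodic points}\label{sec:rigid}

Until the end of the proof of Theorem~\ref{thm:rigid}, we assume that $H^*(M;\F_p)$ is generated in degree two and that $A=A_p$ is not semisimple. We omit the sign $*$ for products in $QH$.

\subsection{The spread of a local factor}
The algebra $A$ is a commutative Frobenius algebra, so each of its local factors has a unique minimal ideal. Choose a primitive idempotent $e$ such that $eA$ is not a field, and a nonzero element $\alpha$ of the minimal ideal of $eA$. Then $\alpha^2=0$. Moreover, $\alpha$ is a multiple of every nonzero element of $eA$, and it annihilates the maximal ideal of $eA$.

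Let $H$ be one-pointed, and put $L=L(H)$. By induction on degree, $A$ is generated by the elements $q^{-1}h$ with $h\in H^2(M;\F_p)$. Hence (F2) gives
\begin{equation}\label{eq:AL}
AL\subset L .
\end{equation}
In particular, $eL$ is a graded free direct summand of $L$. Let $2\delta(H)\ge0$ be the difference between the largest and the smallest degree in a homogeneous $\F_p[q]$-basis of $eL$. We call $\delta(H)$ the \emph{spread}.

\begin{lem}\label{lem:socle}
We have $\alpha L\subset q^{\delta(H)}L$.
\end{lem}

\begin{proof}
For $0\ne\beta\in A$, let $\ell(\beta)$ be the least integer with $q^{\ell(\beta)}\beta\in L$. The spread is the difference between the maximum and the minimum of $\ell$ on $eA\setminus\{0\}$. By \eqref{eq:AL}, $\ell(\gamma\beta)\le\ell(\beta)$ whenever $\gamma\in A$ and $\gamma\beta\ne0$. So the maximum is $\ell(e)$ and the minimum is $\ell(\alpha)$.

If $\alpha\beta\ne0$, then $e\beta$ is a unit of $eA$, so $\ell(\beta)\ge\ell(e)$. Hence
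\[
\ell(\alpha\beta)\le\ell(\alpha)=\ell(e)-\delta(H)\le\ell(\beta)-\delta(H).\qedhere
\]
\end{proof}

The next proposition is the main step.

\begin{prop}\label{prop:growth}
Suppose that $H$ and $H^{(p)}$ are one-pointed and that $H^{(p)}$ has no finite bars. Then
\[
\delta(H^{(p)})\ge p\,\delta(H)+1 .
\]
\end{prop}

\begin{proof}
Put $L=L(H)$, $L'=L(H^{(p)})$ and $\delta=\delta(H)$.

\smallskip
\noindent\textbf{Step 1: the equivariant lattice.}
Since there are no finite bars, $F(H^{(p)})=L'$ injects into $QH$. The first page of the spectral sequence in (E1) therefore injects into the first page of the spectral sequence obtained by inverting $q$. The latter degenerates, by the equivariant PSS isomorphism, and hence so does the former.

The filtration is finite in each degree. Consequently, a homogeneous basis of $L'$ lifts to a homogeneous basis $\{g_i\}$ of $\cL$ over $\F_p[q,u]$, and $\cL/u\cL=L'$. The $g_i$ also form a basis of $QH[u]=\cL[q^{-1}]$ over $\F_p[q^{\pm1},u]$.

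\smallskip
\noindent\textbf{Step 2: divisibility by $q$.}
We claim that for $\gamma\in A$ and $i\ge0$,
\begin{equation}\label{eq:frob}
\gamma L\subset q^iL\qquad\Longrightarrow\qquad\Psi_\gamma\cL\subset q^{pi}\cL .
\end{equation}
Let $\beta\in L$ be homogeneous, and write $\gamma\beta=q^i\beta'$ with $\beta'\in L$. By \eqref{eq:SW},
\[
\Psi_\gamma\St(\beta)=\St(\gamma\beta)=q^{pi}\St(\beta').
\]
By (E2), the matrix of $\Psi_\gamma$ in the basis $\{g_i\}$ therefore has entries in $q^{pi}\Bbbk[[q]]$. These entries also lie in $\F_p[q^{\pm1},u]$, so they lie in $q^{pi}\F_p[q,u]$. This proves \eqref{eq:frob}.

\smallskip
\noindent\textbf{Step 3: comparison of degrees.}
By \eqref{eq:SW}, \eqref{eq:AL} and \eqref{eq:frob}, the operator $\Psi_e$ is an idempotent endomorphism of $\cL$ of degree zero. Modulo $u$ it is multiplication by $e^p=e$. Its image $\cL_e$ is thus a graded free $\F_p[q,u]$-module with $\cL_e/u\cL_e=eL'$. In particular, the degrees of a homogeneous basis of $\cL_e$ differ by at most $2\delta(H^{(p)})$.

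The operator $\Psi_\alpha=\Psi_e\Psi_\alpha\Psi_e$ is an endomorphism of $\cL_e$ of degree zero. It is nonzero, because $\Psi_\alpha(1)=\St(\alpha)\ne0$. It is divisible by $q^{p\delta}$, by Lemma~\ref{lem:socle} and \eqref{eq:frob}. It is also divisible by $u$, by \eqref{eq:SW} and the relation $\alpha^p=0$.

Hence some matrix entry of $\Psi_\alpha$ is a nonzero homogeneous polynomial of degree at least $2(p\delta+1)$. That degree is the difference of the degrees of two basis elements of $\cL_e$.
\end{proof}

\subsection{Proofs of the fixed-point estimates}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Put $r=(n+1)^2$. The map $\varphi$ has a contractible fixed point $P$. Suppose that $P$ is the only fixed point of $\varphi^{p^r}$. After adding a constant to the generating Hamiltonian $H$, all the iterates $H_j=H^{(p^j)}$ with $0\le j\le r$ are one-pointed.

Call the step from $j$ to $j+1$ \emph{admissible} if no eigenvalue of $d\varphi^{p^j}(P)$ is a nontrivial $p$th root of unity. A step that is not admissible increases the algebraic multiplicity of the eigenvalue $1$, which is even and at most $2n$. So at most $n$ steps are not admissible. Since $r-n>n(n+1)$, there are $n+1$ consecutive admissible steps, say from $j_0$ to $j_0+n+1$.

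Let $\nu_j$ be the number of finite bars of $H_j$. By \eqref{eq:les},
\[
\dim V(H_j)=\dim H^*(M;\F_p)+2\nu_j .
\]
By (F4), $\nu_j$ therefore takes a constant value $\nu$ for $j_0\le j\le j_0+n+1$.

A bar of length $b$ contributes to $V(H_j)$ in two degrees that differ by $2b-1$. By (F1), every finite bar thus has length between $1$ and $n$. Applying (F3) $n$ times gives $p^n\nu\le n\nu$, so $\nu=0$.

Proposition~\ref{prop:growth} now applies to each of the $n+1$ steps, and gives
\[
\delta(H_{j_0+n+1})\ge n+1 .
\]
On the other hand, when there are no finite bars, \eqref{eq:les} identifies $L(H_j)/qL(H_j)$ with $V(H_j)$. Then (F1) gives $\delta(H_j)\le n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
By Theorem~\ref{thm:rigid}, it suffices to find a ramified prime. The integral cohomology of $M$ lies in even degrees, so it is torsion-free by Poincar\'e duality. Let $A_\Z$ be this group with the quantum product at $q=1$. It is a commutative ring with $A_\Z\otimes\F_p=A_p$.

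Suppose that no prime is ramified. Then the discriminant of $A_\Z$ is $\pm1$. So $A_\Z$ is a product of rings of integers of number fields of discriminant $\pm1$. By Minkowski's theorem, all these fields equal $\mathbb Q$. Thus $A_\Z$ has a $\Z$-basis of orthogonal idempotents $e_i$.

The Poincar\'e pairing is unimodular and satisfies $\langle a*b,c\rangle=\langle a,b*c\rangle$. Hence the $e_i$ are mutually orthogonal for the pairing, and $\langle e_i,1\rangle=\langle e_i,e_i\rangle=\epsilon_i\in\{\pm1\}$. Write the positive generator of $H^{2n}(M;\Z)$ as $\mathrm{pt}=\sum m_ie_i$. Then
\[
1=\langle\mathrm{pt},1\rangle=\sum\epsilon_im_i,\qquad
0=\langle\mathrm{pt},\mathrm{pt}\rangle=\sum\epsilon_im_i^2 .
\]
The two sums are congruent modulo $2$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Write $M=\prod_i\CP^{a_i-1}$. The condition $N=1$ implies $n\ge3$. We have
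\[
A_p=\bigotimes_i\F_p[y_i]/(y_i^{a_i}-1),
\]
which is semisimple exactly when $p\nmid a_1\cdots a_l$. Theorem~\ref{thm:flex} with $K=p^r$ shows that (i) implies (ii). Clearly (ii) implies (iii), and (iii) implies (i) by Theorem~\ref{thm:rigid}.
\end{proof}

\end{document}
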